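\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3.2cm,top=3.2cm,right=3.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Simplicial volume of surface bundles]{An upper bound for the simplicial volume of surface bundles over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the simplicial volume of a surface bundle with fiber of genus $g\geq 2$ over a closed hyperbolic surface is at most a constant, depending only on $g$, times its Euler characteristic. In particular it is bounded independently of the monodromy, in contrast with the case of mapping tori. Together with the lower bounds of Hoster--Kotschick and Bucher, this determines the simplicial volume up to a factor depending only on $g$. We prove a similar upper bound for Lefschetz fibrations, and we deduce that integration along the fiber preserves bounded classes of degree four.
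\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}
The \emph{simplicial volume} $\|M\|$ of a closed oriented manifold $M$, introduced by M.~Gromov \cite{gr}, is the infimum of the $\ell^1$-norms of the real singular cycles representing the fundamental class. Up to dimensional constants it is multiplicative in products. It is a basic problem to understand what remains of this for fiber bundles.

Let $E\to B$ be an oriented bundle whose fiber $S$ and base $B$ are closed connected oriented surfaces of genera $g,h\geq 2$. M.~Hoster and D.~Kotschick \cite{hk} proved that $\|E\|\geq \|S\|\,\|B\|=4\chi(E)$. M.~Bucher \cite{bu} improved this to
\begin{equation}\label{lower}
\|E\|\geq 6\chi(E) .
\end{equation}
Equality holds for products, and she found bundles for which the inequality is strict.

In this paper we ask for an inequality in the opposite direction. There are infinitely many bundles with given $g$ and $h$, and over simple closed curves in $B$ they contain hyperbolic three-manifolds of arbitrarily large volume. Thus it is not clear that $\|E\|$ is bounded in terms of $g$ and $h$ at all.

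\subsection{Earlier upper bounds}
Bucher and C.~Neofytidis \cite{bn} showed that closed four-manifolds fibering over the circle have simplicial volume zero. This covers the case where the base is a torus. If $E$ is a Kodaira fibration, then it has a K\"ahler--Einstein metric, and Gromov's volume estimate \cite{gr} bounds $\|E\|$ by a constant times $\chi(E)$. By work of B.~Bowditch \cite{bo2} and of F.~Dahmani and K.~Fujiwara \cite{df}, there are only finitely many atoroidal bundles with given $g$ and $h$, so that for these some bound exists. To our knowledge, no bound was available for general monodromy.

\subsection{Main result}

\begin{mainthm}\label{main}
For each $g\geq 2$ there is a constant $C(g)$ such that every oriented bundle $E\to B$ with fiber a closed surface of genus $g$, over a closed oriented surface $B$ of genus at least two, satisfies
\[ \|E\|\leq C(g)\,|\chi(B)| . \]
\end{mainthm}

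By (\ref{lower}) the dependence on $B$ is optimal, for every bundle. Our constant is not explicit. The best constant is at least $12(g-1)$, and we do not know whether it grows linearly with $g$.

\subsection{An example}
Theorem~\ref{main} says that $\|E\|$ is at most a constant times $\|B\|$. Two is the only positive dimension of the base for which this can hold. Indeed, the mapping torus $M_\phi$ of a pseudo-Anosov homeomorphism $\phi$ of $S$ is hyperbolic, so $\|M_\phi\|>0=\|S^1\|$. If $N$ is a closed oriented hyperbolic manifold of dimension at least two, then $M_\phi\times N$ is a bundle with fiber $S$ over $S^1\times N$, and $\|M_\phi\times N\|>0=\|S^1\times N\|$.

\subsection{Lefschetz fibrations}
We prove Theorem~\ref{main} in a form that allows singular fibers. These may have several nodes, of either chirality.

\begin{mainthm}\label{lef}
Let $M$ be a closed oriented four-manifold with a Lefschetz fibration of fiber genus $g\geq 2$ over a closed oriented surface of genus $h$, with $n\geq 0$ singular fibers. If $2h-2+n>0$, then
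\[ \|M\|\leq C(g)\,(2h-2+n) . \]
\end{mainthm}

\subsection{Two applications}
Write $\|\cdot\|_\infty$ for the Gromov norm on real cohomology.

\begin{mainthm}\label{appl}
\textup{(a)} Let $p\colon E\to T$ be an oriented bundle of closed surfaces of genus $g\geq2$ over a CW complex. For all $\alpha\in H^4(E;\R)$, the fiber integral $p_*\alpha\in H^2(T;\R)$ satisfies $\|p_*\alpha\|_\infty\leq \frac12 C(g)\|\alpha\|_\infty$.

\textup{(b)} Fix $g,h,n$ as in Theorem~\ref{lef}. Up to isometry, only finitely many closed real or complex hyperbolic manifolds of real dimension four receive a map of non-zero degree from some Lefschetz fibration with these invariants.
\end{mainthm}

\subsection{Families of pants decompositions}
The volume of a mapping torus is controlled by the length of a path of pants decompositions, as in the work of J.~Brock \cite{br} and I.~Agol \cite{ag}. We use the two-parameter version of such a path. The base is divided into regions, each carrying a pants decomposition of the fiber. These change along certain \emph{tracks}, and the tracks end at \emph{singular points}. A crossing of two tracks that affect disjoint parts of the fiber does not count as a singular point.

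The number of tracks cannot be bounded. Our main technical result, Theorem~\ref{pants}, says that the singular points, and the topology of the regions over which the individual pairs of pants persist, can be bounded linearly in $|\chi(B)|$. As with the hierarchies of H.~Masur and Y.~Minsky \cite{mm2}, the construction is by descending induction over subsurfaces. In place of geodesics we use diagrams of least area on surfaces, in the spirit of A.~Ol'shanskii \cite{ol}. The essential input is R.~Webb's linear isoperimetric inequality for the curve complex \cite{we}. We then build a fundamental cycle to which the closed tracks contribute nothing, using that cyclic groups are amenable.

\subsection{Overview of the paper}
In \S\ref{sec:curves} we collect what we need about curve graphs. In \S\ref{sec:pictures} we extend the isoperimetric inequality from discs to arbitrary surfaces. The families of pants decompositions are constructed in \S\ref{sec:patterns}. In \S\ref{sec:local} we attach chains to pants decompositions, and in \S\ref{sec:cycle} we assemble them into a cycle of small norm. Theorems~\ref{main}, \ref{lef} and~\ref{appl} are proved in \S\ref{sec:proofs}.

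\medskip
\noindent\textit{Notation:} Throughout, $S$ is a closed oriented surface of genus $g\geq 2$. We write $a\ll b$ if $a\leq Cb$ with $C$ depending only on $g$, and $a\ll_K b$ if $C$ may also depend on $K$.

\section{Curve graphs}\label{sec:curves}

\subsection{Curves and pieces}
A \emph{curve} is an isotopy class of essential simple closed curves on $S$. A \emph{multicurve} is a possibly empty set of pairwise disjoint curves. Its \emph{pieces} are the components of $S$ cut along it, taken up to isotopy; there are at most $2g-2$ of them. A piece $Y$ of genus $a$ with $b$ boundary components has \emph{complexity} $\xi(Y)=3a-3+b$. A curve \emph{lies in} $Y$ if it is a non-peripheral curve of $Y$. It \emph{cuts} $Y$ if it lies in $Y$ or crosses $\partial Y$ essentially.

If $\xi(Y)\geq 1$ and $\beta$ cuts $Y$, the subsurface projection $\pr_Y(\beta)$ is a non-empty finite set of curves lying in $Y$, see \cite[\S2]{mm2}. It is equivariant for the mapping class group $\Mod(S)$. We use two standard facts.
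\begin{itemize}
\item[(F)] For each $K$, the sets of curves with pairwise intersection numbers at most $K$ are finite, and form finitely many $\Mod(S)$-orbits.
\item[(P)] Let $\Mod(S)[3]$ be the kernel of the action on $H_1(S;\Z/3)$. If a non-zero power of $\phi\in\Mod(S)[3]$ fixes a curve, then $\phi$ fixes it \cite[Corollary~3.7]{iv}.
\end{itemize}

Let $\xi(Y)\geq1$. The vertices of the \emph{curve graph} $\cG(Y)$ are the curves lying in $Y$. If $\xi(Y)\geq 2$, adjacency means disjointness. If $\xi(Y)=1$ it means minimal intersection, and $\cG(Y)$ is the Farey graph. We allow edge paths to pause at a vertex. The graph $\cG(Y)$ is connected and $\delta$-hyperbolic \cite{mm1}, with $\delta\ll1$.

The group $\Mod(Y)$, taken modulo boundary twists, acts acylindrically on $\cG(Y)$. That is, for each $\epsilon$ there are $D_0,N_0$ such that at most $N_0$ elements move two given points at distance at least $D_0$ both by at most $\epsilon$. See \cite{bo1}, and \cite[Proposition~5.2]{os} for the Farey graph.

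\subsection{Filling loops}
Call a closed edge path in $\cG(Y)$ \emph{$K$-small} if its length and the pairwise intersection numbers of its vertices are at most $K$.

\begin{prop}\label{disc}
There is $K_0\ll1$ such that every closed edge path of length $\ell$ in $\cG(Y)$ bounds a disc diagram with $\ll\ell$ faces, each bounded by a $K_0$-small path.
\end{prop}

\begin{proof}
If $\xi(Y)=1$, use the triangles of the Farey tessellation. If $\xi(Y)\geq3$, the curve complex is simply connected \cite{ha}, and Webb's theorem \cite{we} says that a loop of length $\ell$ in it bounds a disc with $O(\ell)$ triangles.

Let $\xi(Y)=2$. By hyperbolicity it suffices to treat loops of length $\ell\ll 1$. A loop that is not isometrically embedded splits along a shortcut into two shorter loops. It is therefore enough to bound the intersection numbers on an isometrically embedded loop $\alpha_1,\ldots,\alpha_\ell$. By \cite[Corollary~D]{cr}, it suffices to bound the projection distance $d_Z(\alpha_i,\alpha_j)$ for each proper essential subsurface $Z\subset Y$, annular or of complexity one, to which $\alpha_i$ and $\alpha_j$ both project. Projections are coarsely Lipschitz \cite[Lemma~2.3]{mm2}. So we are done if all vertices on one of the two arcs from $\alpha_i$ to $\alpha_j$ project to $Z$.

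Suppose instead that the two arcs contain vertices $\alpha_k$ and $\alpha_l$ that miss $Z$. Both are disjoint from a boundary curve $\beta$ of $Z$ that lies in $Y$. Hence they are at distance exactly two along the loop, and the vertex between them is $\alpha_i$ or $\alpha_j$. In a surface of complexity two, at most one curve is disjoint from two given intersecting curves. Thus $\beta$ equals $\alpha_i$ or $\alpha_j$. But $\beta$ does not project to $Z$, a contradiction.
\end{proof}

We fix $K_0$ from now on.

\subsection{Curves of small displacement}

\begin{lem}\label{displ}
Let $\phi\in\Mod(S)[3]$ preserve $Y$ and act non-trivially on $\cG(Y)$. Let $x,y$ be vertices that $\phi$ moves by at most $\ell$.
\begin{itemize}
\item[(a)] If $\ell\geq 1$, then $d(\phi^m x,y)\ll\ell$ for some $m\in\Z$.
\item[(b)] If $\ell=0$, then $x$ and $y$ are joined by a path of vertices fixed by $\phi$.
\end{itemize}
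\end{lem}

\begin{proof}
By (P), the element $\phi$ has infinite order in $\Mod(Y)$.

(a) We may assume that $D=d(x,y)$ is the minimum of the $d(\phi^mx,y)$. Take $D_0,N_0$ for $\epsilon=4\delta$, and let $c\colon[0,D]\to\cG(Y)$ be a geodesic from $x$ to $y$. Let $0\leq m\leq N_0$, and let $t$ be further than $N_0\ell+2\delta$ from $0$ and $D$. By thinness of quadrilaterals, $c(t)$ is within $2\delta$ of some $\phi^mc(t')$. The inequalities $d(x,\phi^my)\geq D$ and $d(\phi^mx,y)\geq D$ give $|t-t'|\leq2\delta$. Thus $N_0+1$ distinct elements move all these points $c(t)$ by at most $4\delta$. It follows that $D\leq D_0+2N_0\ell+4\delta$.

(b) We may assume that $x$ and $y$ intersect. They do not fill $Y$, since $\phi$ has infinite order. So $\xi(Y)\geq2$, and some boundary curve of the subsurface that they fill lies in $Y$. This curve is adjacent to both, and it is fixed by (P).
\end{proof}

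\section{Pictures on surfaces}\label{sec:pictures}

In this section $Y$ is a piece with $\xi(Y)\geq 1$, and $R$ is a compact connected oriented surface, not a sphere or a torus. We are given a homomorphism from $\pi_1(R)$ to the stabilizer of $Y$ in $\Mod(S)[3]$. All labels below are vertices of $\cG(Y)$, assigned equivariantly in the universal cover of $R$.

A \emph{boundary labeling of length $\ell$} consists of $\ell$ points of $\partial R$ and labels on the components of their complement in $\partial R$, such that consecutive labels are adjacent or equal. A \emph{picture} extending it is a finite piecewise linear graph $\Delta\subset R$, possibly with circle components, that meets $\partial R$ in univalent vertices at the given points, together with labels on the components of $R\setminus\Delta$. We require that these extend the boundary labels, that the labels on the two sides of an edge or circle are adjacent or equal, and that the labels around each interior vertex form a $K_0$-small path. The \emph{area} of the picture is its number of interior vertices. Its \emph{faces} are the components of $R$ cut open along $\Delta$.

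Pictures on a disc are dual to disc diagrams. Cutting $R$ into discs and applying Proposition~\ref{disc}, we see that every boundary labeling extends to a picture.

\begin{prop}\label{picture}
Every boundary labeling of length $\ell$ extends to a picture whose area $N$ and faces $F$ satisfy
\[ N+\sum_F|\chi(F)|\ll|\chi(R)|+\ell . \]
\end{prop}

We need the following separator theorem. For each $\epsilon>0$ there is $r$ such that every graph with $N$ vertices on an orientable surface of genus $a$ has a set of at most $\epsilon N+ra$ vertices whose removal leaves components with at most $r$ vertices. Indeed, one can make the graph planar by removing $O(\sqrt{aN})$ vertices \cite{dv}, and the planar case is in \cite{lt}.

\begin{proof}[Proof of Proposition~\ref{picture}]
Let $\Delta$ be an extension of least area $N$.

\medskip
\noindent\textbf{Claim 1.} If $R$ is a disc or an annulus, then $N\leq C_1\ell$, with $C_1\ll1$.

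\medskip
For a disc this is Proposition~\ref{disc}. Let $R$ be an annulus, with holonomy $\phi$. Suppose first that $\phi$ acts trivially on $\cG(Y)$. Fill both boundary loops by pictures on discs, make a hole in a face of each, and join the holes by an annulus with concentric circles. Next suppose that $\phi$ acts non-trivially. If $\ell=0$, Lemma~\ref{displ}(b) gives a picture consisting of concentric circles. If $\ell\geq1$, then by Lemma~\ref{displ}(a) a suitable arc across $R$ can be labeled by a path of length $\ll\ell$. Cut along this arc and fill the resulting disc.

\medskip
\noindent\textbf{Claim 2.} If $\chi(R)<0$, then $N\ll|\chi(R)|+\ell$.

\medskip
Put $\epsilon=1/(2+2C_1K_0)$. Apply the separator theorem to the graph spanned by the interior vertices of $\Delta$. As the genus of $R$ is at most $|\chi(R)|$, we get a set $U$ with $|U|\leq\epsilon N+r|\chi(R)|$. For each component $Q$ that remains after removing $U$, let $\widehat Q$ be a thin regular neighborhood of $Q$ together with all its complementary discs. Any two of the $\widehat Q$ are nested or disjoint, and each is a disc or is incompressible.

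Those $\widehat Q$ with negative Euler characteristic are pairwise disjoint, so there are at most $|\chi(R)|$ of them. The corresponding $Q$ have at most $r|\chi(R)|$ vertices in total. The other $\widehat Q$ are discs and annuli. The maximal ones among them are disjoint, and their boundaries meet $\Delta$ in at most $K_0|U|+\ell$ points. By Claim~1 and the minimality of $\Delta$, they contain at most $C_1(K_0|U|+\ell)$ vertices. Therefore
\[ N\leq(1+C_1K_0)|U|+r|\chi(R)|+C_1\ell\leq \tfrac12N+(2+C_1K_0)\,r|\chi(R)|+C_1\ell , \]
which proves Claim~2.

\medskip
It remains to treat the faces. We repeatedly erase circle components that bound a disc face, giving the disc the label from outside. Let $e\leq K_0N+\ell$ be the number of edges of $\Delta$ other than circles. Every disc face other than $R$ itself now borders such an edge, so there are at most $2e+|\chi(R)|$ disc faces. Since $\sum_F\chi(F)=\chi(R)+e-N$, the proposition follows.
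\end{proof}

\section{Patterns of multicurves}\label{sec:patterns}

Let $B$ be a compact connected oriented surface with $\chi(B)<0$, with universal cover $\wt B$. Let $\Gamma=\pi_1(B)$ act on curves through a homomorphism $\Gamma\to\Mod(S)[3]$. We assume that a pants decomposition of $S$ has been assigned equivariantly to each component of $\partial\wt B$.

\subsection{Patterns and their cells}

\begin{definition}
A \emph{pattern} $\sigma$ is a triangulation of $B$ together with an equivariant assignment of a multicurve $\sigma(\tau)$ to each triangle $\tau$ of $\wt B$. A triangle meeting a boundary component must carry the given pants decomposition. The pattern is \emph{$K$-bounded} if curves on triangles with a common vertex have intersection number at most $K$. Its \emph{complexity} is the largest complexity of a piece of any $\sigma(\tau)$.
\end{definition}

For an edge or vertex $\tau$, let $\sigma(\tau)$ be the set of curves common to all triangles containing $\tau$. A \emph{cell} is a pair $(\tau,Z)$, where $\tau$ is a simplex of $\wt B$ and $Z$ is a piece of $\sigma(\tau)$. If $\tau'$ is a face of $\tau$, then $Z$ is contained in a unique piece $Z'$ of $\sigma(\tau')$, and we call $(\tau',Z')$ a face of $(\tau,Z)$. The cells thus form a two-dimensional complex $\wt W$, with a free action of $\Gamma$ and an equivariant projection to $\wt B$. All counts below are made in the finite complex $W=\wt W/\Gamma$.

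An edge cell $(e,Z)$ is a \emph{seam} if some curve on an adjacent triangle lies in $Z$. Otherwise it is \emph{plain}, and $Z$ is a piece on each adjacent triangle.

Let $(v,Z)$ be a vertex cell. Go once around $v$ and record, for each triangle, its curves that lie in $Z$. The number of times this record changes is the \emph{valence} of the cell. Cells over $\partial \wt B$ have valence zero. A cell of valence zero meets no seam. At a cell of valence two, the two recorded multicurves have no common curve, so exactly two seams meet there, both with piece $Z$ and with the same two multicurves on their sides. Cells of valence at least three are called \emph{singular}. The seams join up through the cells of valence two to form \emph{tracks}. These are circles, or arcs with singular ends.

Gluing the closed triangles of $W$ along the plain edges only, we obtain finitely many compact connected oriented surfaces, the \emph{sheets}. A sheet $R$ has a \emph{type} $Y$, a piece preserved by $\pi_1(R)$. Its interior vertices are cells of valence zero, and its boundary runs along tracks or lies over $\partial B$. A closed sheet covers $B$, so it has negative Euler characteristic. A \emph{corner} of $R$ is a boundary vertex that maps to a singular cell.

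We define the \emph{size} of the pattern as
\[ s(\sigma)=\sum_{\text{singular cells}}\text{valence}\;+\sum_{\text{sheets }R}|\chi(R)| . \]
The number of corners, and the number of tracks that are arcs, are both $\ll s(\sigma)$. Subdividing the triangulation preserves the size, the complexity and $K$-boundedness.

\begin{thm}\label{pants}
There is a $K$-bounded pattern $\sigma$ of complexity zero with $K\ll1$ and $s(\sigma)\ll|\chi(B)|$.
\end{thm}

The theorem follows from the next proposition.

\begin{prop}\label{step}
Let $\sigma$ be a $K$-bounded pattern of complexity $k\geq1$. There is a $K'$-bounded pattern $\sigma'$ of complexity less than $k$, with $K'\ll_K1$ and $s(\sigma')\ll_Ks(\sigma)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{pants}]
Put the given pants decompositions on a collar of $\partial B$, and the empty multicurve elsewhere. This pattern is $0$-bounded, of complexity $3g-3$ and size $|\chi(B)|$. Apply Proposition~\ref{step} at most $3g-3$ times.
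\end{proof}

\subsection{Proof of Proposition~\ref{step}}
For a vertex $v$ of $\wt B$, let $A(v)$ be the set of curves on the triangles containing $v$. We enlarge it to a finite set $A^+(v)$ with the following property. Let $Y$ be a piece of positive complexity of a multicurve contained in $A(v)$. Then $A^+(v)$ contains $\pr_Y(\beta)$ for all $\beta\in A(v)$ that cut $Y$, and any two of these projected curves are joined in $\cG(Y)$ by a path with vertices in $A^+(v)$. By (F) we can do this equivariantly, with the cardinality of $A^+(v)$ and its intersection numbers $\ll_K1$.

Let $R$ be a sheet of type $Y$ with $\xi(Y)=k$. It has no boundary over $\partial B$. Consider a boundary edge of $R$, lying between a triangle $\tau$ on the side of $R$ and another triangle $\tau'$.

\medskip
\noindent\textbf{Claim 1.} Some curve of $\sigma(\tau')$ cuts $Y$.

\medskip
Otherwise $Y$ is contained in a piece $Y'$ of $\sigma(\tau')$. Since $\xi(Y')\leq k$, we have $Y'=Y$. The edge is then plain, a contradiction.

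\medskip
The projections to $Y$ of the curves of $\sigma(\tau')$ thus form a non-empty finite set, which is constant along $\partial R$ between corners. On each boundary arc between consecutive corners we choose a member of this set as a label. On a boundary circle without corners we do the same. This is possible equivariantly, because the holonomy permutes the finite set and hence fixes it pointwise by (P).

At a corner over $v$, we join the two adjacent labels by a path in $A^+(v)$ of length $\ll_K1$, inserted along a very short boundary arc. If $R$ has $m_R$ corners, we obtain a boundary labeling of length $\ell_R\ll_Km_R$. Extend it to a picture as in Proposition~\ref{picture}, of area $N_R$, and shrink the short arcs back to the corners. The picture now meets $\partial R$ only in corners. Summing over all sheets of complexity $k$, we have
\begin{equation}\label{total}
\sum_R\Big(\ell_R+N_R+\sum_{F\subset R}|\chi(F)|\Big)\ll_Ks(\sigma) .
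\end{equation}

Subdivide $B$ so that the images of all these pictures lie in the one-skeleton. Define $\sigma'(\tau)$ by adding to $\sigma(\tau)$, for each of its pieces $Y$ of complexity $k$, the label of the face containing $(\tau,Y)$. This is a pattern of complexity less than $k$.

\medskip
\noindent\textbf{Claim 2.} The pattern $\sigma'$ is $K'$-bounded with $K'\ll_K1$, and the total valence of its singular cells is $\ll_Ks(\sigma)$.

\medskip
Let $v$ be a vertex of the subdivision. Curves in different pieces of $\sigma(v)$ are disjoint, so we can consider each old cell $(v,Z)$ separately. It splits into at most $2g-2$ new cells. The valence of each of these is at most the number of changes of $\sigma'$ inside $Z$ around $v$. There are three cases.
\begin{itemize}
\item The old valence is zero. Then either no curve is added in $Z$, or the cell is an interior point of one of the sheets $R$. In the latter case the curves added around $v$ are one label, two adjacent labels, or the labels of a $K_0$-small path. More than two changes occur only at the vertices of the picture, where there are at most $K_0$.
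\item The old valence is two. No edge of a picture ends here, so there are still at most two changes. The added curves are projections of old ones, and have bounded intersection numbers with them and with each other.
\item The old cell is singular. All curves around $v$ that lie in $Z$ belong to $A^+(v)$. The number of changes grows by at most the number of ends of edges of pictures at the cell.
\end{itemize}
Together with (\ref{total}) this proves Claim~2. Note that crossings in $B$ between pictures in different pieces create no singular cells.

\medskip
\noindent\textbf{Claim 3.} The sheets $R'$ of $\sigma'$ satisfy $\sum|\chi(R')|\ll_Ks(\sigma)$.

\medskip
The new sheets are assembled from two kinds of surfaces. First, there are the old sheets of complexity less than $k$. Second, for each face $F$ of a picture, with label $\lambda$ in $Y$, there is the cover of $F$ of degree one or two given by the components of $Y$ cut along $\lambda$. By (\ref{total}), the sum of $|\chi|$ over all these surfaces is $\ll_Ks(\sigma)$.

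The relevant multicurves are constant along each edge or circle of a picture, and along each old track. The surfaces are therefore glued along entire such arcs and circles. Gluing along a circle does not increase the sum of $|\chi|$ over the components, and gluing along an arc increases it by at most one. The number of arcs is $\ll_Ks(\sigma)$. This proves Claim~3, and the proposition. \qed

\section{Local chains}\label{sec:local}

\subsection{Coning off abelian subgroups}
For a non-empty set $\Lambda$, let $C_*(\Lambda)$ be the oriented real chain complex of the full simplex on $\Lambda$, with its $\ell^1$-norm. It is a resolution of $\R$, and simplices with a repeated vertex are zero in it.

Call a group $Q$ \emph{admissible} if it is non-trivial and is a free product of finitely many infinite cyclic groups and fundamental groups of closed orientable surfaces. Such a group is torsion-free and has no homology above degree two. Its maximal abelian subgroups are malnormal, and are isomorphic to $\Z$ or $\Z^2$. Let $\cL(Q)$ be the set of these subgroups, on which $Q$ acts by conjugation. We put
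\[ \A_*(Q)=C_*(\cL(Q))_Q , \]
the complex of coinvariants, with the quotient norm.

\begin{lem}\label{cone}
For $j\geq2$, the group $H_j(\A(Q))$ is the $j$-th real homology group of $Q$ relative to its conjugacy classes of maximal abelian subgroups. We have $H_4(\A(Q))=0$. If $Q$ contains no $\Z^2$, then also $H_3(\A(Q))=0$.
\end{lem}

\begin{proof}
By malnormality and torsion-freeness, simplices of positive dimension have trivial stabilizers. Thus the $C_j(\cL(Q))$ with $j\geq1$ form a free resolution of $I=\ker(C_0(\cL(Q))\to\R)$. For $j\geq2$ we get $H_j(\A(Q))=H_{j-1}(Q;I)$, which is the relative homology group \cite{be}. It lies in an exact sequence
\[ H_j(Q)\longrightarrow H_j(\A(Q))\longrightarrow\bigoplus_{A\in\cL(Q)/Q}H_{j-1}(A) . \]
The vanishing statements follow.
\end{proof}

For a piece $Z$ write $\A(Z)=\A(\pi_1Z)$. Inclusions of pieces and mapping classes induce chain maps between these complexes, independent of base points. We abbreviate $\cL=\cL(\pi_1S)$ and $\A=\A(S)$. The group $\Mod(S)$ acts on $\A$ by isometries.

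The fundamental class of $(Z,\partial Z)$ defines a class $[Z]\in H_2(\A(Z))$. If $Z$ is cut along a multicurve, then $[Z]$ is the sum of the images of the classes of the resulting pieces, as this already holds in homology relative to $\partial Z$ and the multicurve.

\subsection{Chains attached to pants decompositions}

\begin{lem}\label{chains}
To pants decompositions $P,P'$ of a piece $Z$ one can assign chains $a_Z(P)\in\A_2$ and $b_Z(P,P')\in\A_3$, equivariantly for $\Mod(S)$, with the following properties.
\begin{itemize}
\item[(i)] The chain $a_Z(P)$ is a cycle, and is a sum of cycles $a(Y)$ over the pairs of pants $Y$ of $P$. If $Z=S$ it represents $[S]$.
\item[(ii)] We have $\partial b_Z(P,P')=a_Z(P')-a_Z(P)$ and $b_Z(P',P)=-b_Z(P,P')$. The chain $b_Z(P,P')$ is the sum of the corresponding chains for the components of $Z$ cut along the common curves of $P$ and $P'$.
\item[(iii)] Suppose that the curves of $P,P',P''$ have intersection numbers at most $K$. Then $a_Z(P)$ and $b_Z(P,P')$ have norm $\ll_K1$, and
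\[ b_Z(P,P')+b_Z(P',P'')+b_Z(P'',P) \]
is the boundary of a chain of norm $\ll_K1$.
\end{itemize}
\end{lem}

\begin{proof}
The stabilizer of a pair of pants $Y$ acts on $\A(Y)$ through a finite group. By averaging, we can choose cycles in the complexes $\A_2(Y)$ representing $[Y]$, equivariantly. Their images in $\A$ are the $a(Y)$, and (i) holds.

Suppose that $\xi(Z)\geq1$ and that $P$ and $P'$ have no common curve. Then they fill $Z$. So the stabilizer of $Z$ and the unordered pair $\{P,P'\}$ acts on $\A(Z)$ through a finite group. The cycles in $\A(Z)$ given by $P$ and $P'$ both represent $[Z]$. Choose a chain bounding their difference, and average it over the finite group, with a sign for the elements that exchange $P$ and $P'$. Map the result to $\A$, and extend over the orbit by equivariance and antisymmetry. For general $P,P'$ we take the sum in (ii) as the definition, pairs of pants contributing zero.

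The chain displayed in (iii) is a cycle, hence a boundary by Lemma~\ref{cone}. The bounds follow from (F) and equivariance.
\end{proof}

\section{A cycle of small norm}\label{sec:cycle}

We return to the setting of \S\ref{sec:patterns}, and fix a pattern $\sigma$ as in Theorem~\ref{pants}. Every triangle carries a pants decomposition. Triangles are oriented as $B$ is.

\subsection{The chain of a pattern}
In the complex $(\A\otimes C_*(\wt W))_\Gamma$ we define a four-chain
\begin{equation}\label{z0}
z_0=\sum_{(\tau,Y)}a(Y)\otimes(\tau,Y)+\sum_{(e,Z)}b_Z(P_e,P'_e)\otimes(e,Z)+\sum_{(v,Z)}c(v,Z)\otimes(v,Z) .
\end{equation}
The sums run over the triangles, the seams and the singular cells of $W$. Each seam is given an orientation, and $P_e,P_e'$ are the pants decompositions of $Z$ on its left and right. The chains $c(v,Z)\in\A_4$ are chosen as follows.

In the differential of the first two sums, the terms on interior edge cells cancel, by Lemma~\ref{chains}(i) and (ii). Let $(v,Z)$ be a vertex cell of valence $k$, with successive pants decompositions $P_1,\ldots,P_k$ of $Z$. By the additivity in (ii), its coefficient is
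\[ \pm\sum_{i\in\Z/k}b_Z(P_i,P_{i+1}) . \]
This vanishes if the cell is not singular. Otherwise we split it into the cycles of the triples $(P_1,P_i,P_{i+1})$. By (iii), we can cancel it by the boundary of a chain $c(v,Z)$ of norm $\ll k$. With this choice, the differential of $z_0$ is the sum of the terms $a(Y)\otimes(e,Y)$ over the edge cells above $\partial B$.

\subsection{Labeling the vertices}
Let $X=\cL(\Gamma)$. Every element of $\Gamma$ fixes a point of $X$, and the stabilizers are cyclic. A \emph{labeling} is an equivariant map $\psi$ from the vertices of $\wt W$ to $X$ that sends every vertex over a component of $\partial\wt B$ to the stabilizer of that component. It induces a chain map $C_*(\wt W)\to C_*(X)$ that kills the edges over the boundary. Hence $\psi_*z_0$ is a cycle in $(\A\otimes C_*(X))_\Gamma$.

\begin{prop}\label{small}
There is a labeling $\psi$ with $\|\psi_*z_0\|_1\ll|\chi(B)|$.
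\end{prop}

\begin{proof}
Call a cell \emph{visible} if its vertices have distinct labels. Only visible cells contribute to $\psi_*z_0$.

Label the singular cells arbitrarily. Orient each track that is an arc, and give the interior vertices of its lifts the label of their initial vertex. On each lift of a closed track use a constant label fixed by the stabilizer of the lift, which is cyclic. Then each arc contains at most one visible seam, and closed tracks contain none. So the second and third sums in (\ref{z0}) contribute $\ll s(\sigma)$.

The vertices not yet labeled are the interior vertices of the sheets. Let $R$ be a sheet with $m$ corners. Choose a spanning forest of its one-skeleton in which each tree contains exactly one boundary vertex. If $R$ is closed, choose a spanning tree and label one of its vertices arbitrarily. Extend $\psi$ so that it is constant on each lifted tree.

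We bound the number $V$ of visible triangles in $R$. A triangle has zero, two or three visible edges. Join their midpoints by a segment in the second case, and by a tripod in the third. This gives a graph $\Theta\subset R$ with $V$ trivalent vertices and $m'\leq m$ ends on $\partial R$. We may assume that $\Theta$ is non-empty. If $F$ runs over the components of $R$ cut along $\Theta$, then
\[ \chi(R)=\sum_F\chi(F)-\tfrac12(V+m') . \]
The forest is disjoint from $\Theta$, and each $F$ contains a vertex of the triangulation. So there is only one $F$ if $R$ is closed, and otherwise each $F$ meets $\partial R$. An $F$ that contains a whole boundary circle of $R$ disjoint from $\Theta$ is not a disc. Hence the number of discs is at most $m$, or at most $1\leq|\chi(R)|$ in the closed case. We obtain $V\leq2m+4|\chi(R)|$.

Summing over the sheets, we see that the first sum in (\ref{z0}) also contributes $\ll s(\sigma)$. We conclude by Theorem~\ref{pants}.
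\end{proof}

\section{Bounds for the simplicial volume}\label{sec:proofs}

We use the following consequence of Gromov's mapping theorem, the duality principle, and the fact that amenable actions compute bounded cohomology isometrically; see \cite{gr} and \cite[Chapters~4--7]{fr}. Let $M$ be a closed connected oriented $k$-manifold, and let $H=\pi_1(M)$ act on a non-empty set $\Omega$ with amenable stabilizers. Then $\|M\|$ equals the $\ell^1$-seminorm of the canonical image of $[M]$ in $H_k(C_*(\Omega)_H)$.

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{lef}]
The first theorem is the case $n=0$ of the second. Remove small open discs around the critical values from the base. Let $B$ be a finite connected cover of the remaining surface, of degree $d$, on which the monodromy lies in $\Mod(S)[3]$. Then $|\chi(B)|=d(2h-2+n)$. The monodromy along each boundary component $\partial_iB$ is a multitwist, so it preserves a pants decomposition. Thus \S\S\ref{sec:patterns}--\ref{sec:cycle} apply. Let $\psi$ be as in Proposition~\ref{small}. We have to relate $\psi_*z_0$ to $[M]$.

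Let $E\to B$ be the induced surface bundle. Write $G=\pi_1(E)$ and $H=\pi_1(M)$. The boundary component $\partial_iE$ maps into a neighborhood $N_i\subset M$ of a singular fiber. Write $G_i=\pi_1(\partial_iE)$ and $H_i=\pi_1(N_i)$. Since $N_i$ retracts onto a nodal surface, $H_i$ is admissible. Choose a lift $\wt\partial_i$ of $\partial_iB$ preserved by $G_i$, and let $x_i\in X$ be its stabilizer in $\Gamma$. The $x_i$ lie in distinct orbits.

The group $G$ acts on $\cL$ by conjugation, and on $X$ through $\Gamma$. The stabilizers of points of $\cL\times X$ are extensions of cyclic groups by cyclic groups. The image of such a group in $H_i$ is abelian, by malnormality, so it fixes a point of $\Omega_i=\cL(H_i)$. Let $\Omega$ be the disjoint union of the $H/A$ over all amenable subgroups $A\subset H$. We can then choose equivariant maps $\cL\times\{x_i\}\to\Omega_i\to\Omega$, and extend their composites to an equivariant map $\cL\times X\to\Omega$.

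We consider three systems, each consisting of a resolution $D$ of $\R$ and resolutions $D_i$ mapping to it:
\begin{align*}
D^1&=C_*(\cL)\otimes C_*(\wt B), & D^1_i&=C_*(\cL)\otimes C_*(\wt\partial_i),\\
D^2&=C_*(\cL)\otimes C_*(X), & D^2_i&=C_*(\cL)\otimes x_i,\\
D^3&=C_*(\Omega), & D^3_i&=C_*(\Omega_i).
\end{align*}
The groups acting are $G$ and $G_i$ in the first two rows, and $H$ and $H_i$ in the third. An equivariant labeling $\psi_0$ of the vertices of $\wt B$ by $X$, equal to $x_i$ on $\wt\partial_i$, gives a map from the first system to the second. The shuffle product, averaged over the orderings of the vertices and followed by the maps just chosen, gives a map from the second to the third. In degree four the latter has norm at most $\binom42=6$.

Let $\mathbf H^j$ be the fourth homology of the cone of the map from $\bigoplus_iD^j_i$ to $D^j$, after taking coinvariants. By acyclicity, the singular chains of the universal covers of $E$ and of the $\partial_iE$ map equivariantly to each system, uniquely up to a compatible chain homotopy. So $[E,\partial E]$ defines classes $u_j\in\mathbf H^j$, with $u_1\mapsto u_2\mapsto u_3$. The map $(E,\partial E)\to(M,\bigcup N_i)$ has degree $d$. Therefore $u_3$ is the image of $d[M]$.

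\medskip
\noindent\textbf{Claim.} The cycle $\psi_*z_0$ represents $u_2$.

\medskip
We have $\mathbf H^1=H_4\big((\A\otimes C_*(\wt B,\partial\wt B))_\Gamma\big)$. Filter by the degree in $B$. Since $H_3(\A)=H_4(\A)=0$ by Lemma~\ref{cone}, the spectral sequence gives
\[ \mathbf H^1=H_2\big(B,\partial B;H_2(\A)\big) . \]
By comparison with the Serre spectral sequence, $u_1$ corresponds to $[S]\otimes[B,\partial B]$. By Lemma~\ref{chains}(i), so does the image of $z_0$ under the projection $\wt W\to\wt B$. Thus $u_2$ is represented by the image of $z_0$ under the labeling of $\wt W$ pulled back from $\psi_0$. This labeling agrees with $\psi$ over $\partial\wt B$. As $\Gamma$ acts freely on $\wt W$ and $C_*(X)$ is acyclic, the two induce chain maps that are equivariantly homotopic relative to the boundary. The claim follows.

\medskip
Let $z$ be the image of $\psi_*z_0$ in $C_4(\Omega)_H$. By the claim, $z$ and $d[M]$ have the same image in $\mathbf H^3$. They therefore differ by a class coming from $\bigoplus_iH_4(\A(H_i))$, and this group is zero by Lemma~\ref{cone}. So $z$ represents $d[M]$, and Proposition~\ref{small} gives
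\[ d\,\|M\|\leq\|z\|_1\leq6\,\|\psi_*z_0\|_1\ll|\chi(B)|=d\,(2h-2+n) . \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{appl}]
(a) We may assume that $T$ is connected and that $\|\alpha\|_\infty$ is finite. For $\beta\in H_2(T;\mathbb Q)$, the seminorm $\|\beta\|_1$ is the infimum of $2|\chi(B)|/k$ over the maps $f\colon B\to T$ from closed surfaces of genus at least two with $f_*[B]=k\beta$ and $k>0$; see \cite{bg}. For such a map, Theorem~\ref{main} gives
\[ k\,|\langle p_*\alpha,\beta\rangle|\leq\|\alpha\|_\infty\,\|f^*E\|\leq C(g)\,\|\alpha\|_\infty\,|\chi(B)| . \]
Hence $|\langle p_*\alpha,\beta\rangle|\leq\frac12C(g)\|\alpha\|_\infty\|\beta\|_1$. This extends to real classes by continuity on finite-dimensional subspaces, and (a) follows from the Hahn--Banach theorem.

(b) If $M\to N$ has non-zero degree, then $\|N\|\leq\|M\|\leq C(g)(2h-2+n)$. For real or complex hyperbolic $N$, the simplicial volume is a fixed positive multiple of the Riemannian volume \cite{gr}. The volume of $N$ is therefore bounded, and Wang's finiteness theorem \cite{wa} applies.
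\end{proof}

\end{document}
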